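\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Wu--Yau theorem for singular and quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

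\begin{abstract}
We extend the Wu--Yau theorem to spaces with singularities or with a boundary. Consider a K\"ahler metric, not necessarily complete, whose holomorphic sectional curvature has a negative upper bound. We prove: (a) a compact K\"ahler semi-log canonical pair with reduced boundary has ample log canonical class if its smooth open part carries such a metric dominating an ambient K\"ahler form, and (b) a quasi-projective manifold carrying any such metric is embedded by its logarithmic pluricanonical forms. The second result strengthens Guenancia's theorem that the manifold is of log general type. Both follow from an $L^2$ form of the Schwarz lemma, applied to solutions of Monge--Amp\`ere equations of Poincar\'e type.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Negative curvature of a K\"ahler manifold is expected to force positivity of its canonical bundle. For the holomorphic sectional curvature, which does not determine the sign of the Ricci curvature, this expectation was made precise in a conjecture of Yau: a compact K\"ahler manifold with negative holomorphic sectional curvature has ample canonical bundle. After partial results such as \cite{HLW}, the conjecture was proved by Wu and Yau \cite{WY16} for projective manifolds and by Tosatti and Yang \cite{ToY} in general. Diverio and Trapani \cite{DT} then treated quasi-negative curvature.

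The spaces that occur in birational geometry and in moduli theory are usually singular or non-compact, and for these less is known. Wu and Yau \cite{WY20} construct K\"ahler--Einstein metrics on complete manifolds whose holomorphic sectional curvature lies between two negative constants. The work closest to ours is that of Guenancia \cite{Gue22}. He proves that singular subvarieties of a negatively curved compact K\"ahler manifold are of general type, and that a quasi-projective manifold is of log general type if it has a K\"ahler metric whose holomorphic sectional curvature has a negative upper bound. Thus the relevant canonical class is known to be \emph{big}. On a projective manifold one passes from big to ample by using the absence of rational curves. This argument breaks down in the presence of singularities or of a boundary (see Example \ref{ex:points}), and to our knowledge the question of ampleness has remained open in both settings.

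In this paper we answer it. Call a K\"ahler metric \emph{negatively curved} if its holomorphic sectional curvature is at most $-\kappa$ for some constant $\kappa>0$. We assume neither completeness nor a lower bound for the curvature. Our result for singular spaces is

\begin{theorem}\label{main:singular}
Let $X$ be a compact complex space with a K\"ahler form $\omega_X$, and let $D$ be a reduced divisor, possibly zero, such that $(X,D)$ is semi-log canonical. Suppose that $X_\reg\setminus D$ carries a negatively curved K\"ahler metric $\gamma$ with $\gamma\ge c\,\omega_X$ for some constant $c>0$. Then $K_X+D$ is ample. In particular, $X$ is projective.
\end{theorem}

In other words, $(X,D)$ is a stable pair. For smooth $X$ and $D=0$ this is the theorem of Wu--Yau and Tosatti--Yang. The inequality $\gamma\ge c\,\omega_X$, which is automatic in that case, cannot be dropped in general (Example \ref{ex:ball}). Without it, we still obtain ampleness on the open set where the metric lives.

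\begin{theorem}\label{main:open}
Let $Y$ be a smooth projective variety and $D$ a reduced simple normal crossing divisor. If $U=Y\setminus D$ carries a negatively curved K\"ahler metric, then the augmented base locus $\Bp(K_Y+D)$ is contained in $D$. In particular, $|m(K_Y+D)|$ embeds $U$ in projective space for all sufficiently divisible $m>0$.
\end{theorem}

Theorem \ref{thm:volumes} adds a lower bound for the restricted volume of $K_Y+D$ along every subvariety that meets $U$. One consequence of Theorem \ref{main:open} is that for projective varieties with isolated singularities, neither log canonicity nor a lower bound on the metric is needed.

\begin{corollary}\label{main:isolated}
Let $X$ be a normal projective variety with isolated singularities and with $K_X$ $\Q$-Cartier. If $X_\reg$ carries a negatively curved K\"ahler metric, then $K_X$ is ample.
\end{corollary}

Both theorems are deduced from the following comparison between the metric and the positive part of an adjoint class. We write $\{\eta\}$ for the class of a closed form, and $\{E\}=2\pi c_1(E)$ for a $\Q$-divisor $E$.

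\begin{theorem}\label{main:current}
Let $W$ be a compact K\"ahler manifold of dimension $n$, let $B$ be a reduced simple normal crossing divisor, and let $\gamma$ be a K\"ahler metric on $V=W\setminus B$ with holomorphic sectional curvature at most $-\kappa<0$. Suppose that
\[ \{K_W+B\}+\{\eta\}=P+\{N\}, \]
where $\eta$ is a smooth closed semipositive $(1,1)$-form, $P$ is a nef class with $P^n>0$, and $N$ is an effective $\Q$-divisor with $P^{n-1}\cdot\{N\}=0$. Set $a=\frac{n+1}{2n}\kappa$. Then $P$ contains a closed positive current $T$ with no nonzero Lelong numbers such that $T\ge a\gamma$ on $V$. Moreover, $P^n\ge (na)^n\int_V\gamma^n$.
\end{theorem}

\subsection*{Comments on proofs}
As in \cite{WY16,ToY}, we compare $\gamma$ with twisted K\"ahler--Einstein metrics by means of Royden's Schwarz lemma. The divisor $N$ contributes negatively to the Ricci curvature of these metrics, so the maximum principle gives no uniform bound. From Guenancia \cite{Gue16,Gue22} we take the idea of smoothing $N$ and controlling its total contribution through the identity $P^{n-1}\cdot\{N\}=0$. The use of canonical models to produce such an identity also comes from \cite{Gue22}, where the Schwarz inequality is integrated to bound the volume from below.

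A volume bound does not see proper subvarieties. The additional ingredient here is Proposition \ref{prop:schwarz}, which bounds in $L^2$ the amount by which the \emph{pointwise} Schwarz lemma fails. In the limit this amount is zero, and we obtain an inequality of currents. A barrier argument in the style of Tsuji \cite{Tsuji} shows that the limit has no Lelong numbers. Demailly's regularization theorem then transfers the inequality to all subvarieties, including those lying over the singularities or the boundary. The minimal model program is used only for Theorem \ref{main:open} and its corollary.

\subsection*{Organization of the paper}
The $L^2$ Schwarz lemma is proved in \S\ref{sec:schwarz}, and Theorem \ref{main:current} in \S\ref{sec:analytic}. In \S\ref{sec:algebraic} we deduce the ampleness statements and give examples that delimit them. Appendix \ref{sec:review} states the results that we quote from pluripotential theory and birational geometry.

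\subsection*{Notation}
We work over $\C$. Manifolds are connected, and $n\ge1$ denotes the dimension. We put $dd^c=i\partial\bar\partial$, $\Ric\omega=-dd^c\log\omega^n$, and $\Delta_\omega=\tr_\omega dd^c$, where $(\tr_\omega\beta)\,\omega^n=n\,\beta\wedge\omega^{n-1}$. Gradients are normalized so that $\int f\Delta_\omega g\,\omega^n=-\int\langle\nabla f,\nabla g\rangle\,\omega^n$ for $f$ of compact support. The letter $a$ stands for $\frac{n+1}{2n}\kappa$.

\section{Negatively curved metrics and the Schwarz lemma}\label{sec:schwarz}

In this section, we recall Royden's inequality and derive from it a Schwarz lemma that tolerates an integrable error in the Ricci lower bound.

\subsection{Royden's inequality}
For a K\"ahler metric $\gamma=i\sum\gamma_{j\bar k}\,dz_j\wedge d\bar z_k$, we normalize the curvature tensor by $R_{j\bar kl\bar m}=-\partial_l\partial_{\bar m}\gamma_{j\bar k}$ at the center of normal coordinates.

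\begin{definition}
The metric $\gamma$ has \emph{holomorphic sectional curvature at most $-\kappa$} if $R(\xi,\bar\xi,\xi,\bar\xi)\le-\kappa|\xi|_\gamma^4$ for all $(1,0)$-vectors $\xi$.
\end{definition}

The next statement is the Chern--Lu formula combined with Royden's lemma \cite{Royden}; see also \cite{WY16}. It is a pointwise computation.

\begin{lemma}\label{lem:royden}
Let $\omega$ and $\gamma$ be K\"ahler metrics on a manifold of dimension $n$. Assume that $\gamma$ has holomorphic sectional curvature at most $-\kappa<0$, and that $\Ric\omega\ge-(1+b)\,\omega$ for a continuous function $b\ge0$. Then
\[ \Delta_\omega\log\tr_\omega\gamma\ \ge\ a\tr_\omega\gamma-1-b. \]
\end{lemma}

\subsection{The Schwarz lemma in $L^2$}
If $\omega$ is complete and $b=0$, the classical conclusion is that $a\tr_\omega\gamma\le1$. We now measure the failure of this bound for general $b$. Integral methods for Schwarz lemmas on complete manifolds have been used before; see, for example, \cite{LiYau}.

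\begin{proposition}\label{prop:schwarz}
In the situation of Lemma \ref{lem:royden}, assume that $\omega$ is complete and has finite volume. Set
\[ w=\max\bigl\{(a\tr_\omega\gamma)^{1/2}-1,\ 0\bigr\}. \]
Then $\int w^2\,\omega^n\le\int b\,\omega^n$.
\end{proposition}

\begin{proof}
All integrals are taken against $\omega^n$, and we may assume that $\int b<\infty$. The function $u=\log(a\tr_\omega\gamma)$ satisfies $\Delta_\omega u\ge e^u-1-b$. The function $\phi=w/(1+w)$ is locally Lipschitz and takes values in $[0,1]$. On $\{u>0\}$ we have $1+w=e^{u/2}$, and therefore
\[ \nabla\phi=\frac{\nabla u}{2(1+w)},\qquad \phi\,(e^u-1)=\frac{w^2(w+2)}{1+w}\ge w^2. \]
On $\{u\le0\}$ the functions $w$ and $\phi$ vanish, and $\nabla\phi=0$ almost everywhere.

Let $0\le\chi\le1$ be a Lipschitz function with compact support. Multiplying the differential inequality by $\chi^4\phi$ and integrating by parts, we get
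\begin{align*}
\int\chi^4w^2&\le\int b+\int_{\{u>0\}}\Bigl(4\chi^3\phi\,|\nabla\chi|\,|\nabla u|-\frac{\chi^4|\nabla u|^2}{2(1+w)}\Bigr)\\
&\le\int b+8\int\chi^2|\nabla\chi|^2\phi^2(1+w)\ \le\ \int b+8\int\chi^2w\,|\nabla\chi|^2.
\end{align*}
The second step uses $4xy\le\frac12x^2+8y^2$. By completeness, there are such functions $\chi_j$ with $\chi_j\to1$ pointwise and $|\nabla\chi_j|\le1/j$. Since $2\chi_j^2w\le\chi_j^4w^2+1$, we find
\[ \Bigl(1-\frac4{j^2}\Bigr)\int\chi_j^4w^2\le\int b+\frac4{j^2}\int1. \]
The volume is finite, so Fatou's lemma finishes the proof.
\end{proof}

\section{The analytic theory}\label{sec:analytic}

This section contains the proof of Theorem \ref{main:current}, whose notation and hypotheses are in force throughout. We construct complete metrics on $V$ to which Proposition \ref{prop:schwarz} applies, bound their potentials, show that the error term tends to zero, and pass to the limit.

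\subsection{The Monge--Amp\`ere equations}
Fix a smooth form $\theta\in P$. Let $s_i$ be sections defining the components of $B$, and choose smooth metrics on the corresponding line bundles. By Theorem \ref{thm:currents}(1), there are a quasi-plurisubharmonic function $g\le0$ and a K\"ahler form $\omega_0$ on $W$ with
\begin{equation}\label{eq:g}
\theta+dd^cg\ge2\omega_0,
\end{equation}
such that $g$ is smooth outside a proper analytic subset $G$ and tends to $-\infty$ along $G$. After adding a small positive multiple of $\sum\log|s_i|^2$ and a constant to $g$, and shrinking $\omega_0$, we may also assume that $G\supset B$ and that $g\le c_0\sum\log|s_i|^2+O(1)$ for some $c_0>0$.

Rescale the norms $|s_i|$ as in \S\ref{sec:poincare}, so that $\rho=-\sum\log\bigl((\log|s_i|^2)^2\bigr)$ is nonpositive and $\widehat\omega=\omega_0+dd^c\rho$ is a metric of Poincar\'e type on $V$. The bound on $g$ shows that for each $\tau>0$ there is a constant $C_\tau$ with
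\begin{equation}\label{eq:rho}
\rho\ge\tau g-C_\tau.
\end{equation}

Next we smooth $N$. Choose $r>0$ with $rN$ integral. Let $\sigma\le1$ be the squared norm of the canonical section of $\mathcal O_W(rN)$ for a smooth metric, and let $r\theta_N$ be the curvature form of that metric. Fix $C_0>0$ with $\theta_N\ge-C_0\omega_0$. For $0<\eps\le1$, put
\[ \Theta_\eps=\theta_N+\tfrac1r\,dd^c\log(\sigma+\eps),\qquad \lambda_\eps=\frac{\eps}{\sigma+\eps},\qquad \beta_\eps=\Theta_\eps+C_0\lambda_\eps\,\omega_0. \]
Since $\log(\sigma+\eps)$ is a convex function of $\log\sigma$, we have $dd^c\log(\sigma+\eps)\ge-(1-\lambda_\eps)\,r\theta_N$ away from $N$, and hence everywhere. Thus $\Theta_\eps\ge\lambda_\eps\theta_N$, so that $\beta_\eps\ge0$.

The form $\theta+\theta_N-\eta$ represents $\{K_W+B\}$. By the $\partial\bar\partial$-lemma, there is a volume form $\Omega$ on $V$ such that $\prod|s_i|^2\,\Omega$ extends to a smooth positive volume form on $W$ and $dd^c\log\Omega=\theta+\theta_N-\eta$ on $V$. As $P$ is nef, for each $0<\delta\le1$ we can choose $f_\delta\in C^\infty(W)$ for which
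\[ \theta_\delta=\theta+\delta\omega_0+dd^cf_\delta \]
is a K\"ahler form. Apply Theorem \ref{thm:poincare} to $\theta_\delta$ and the volume form $e^{f_\delta}(\sigma+\eps)^{1/r}\Omega$, and add $f_\delta$ to the solution. We obtain $\psi_{\delta,\eps}\in C^\infty(V)$, with $\psi_{\delta,\eps}-\rho$ bounded, such that
\begin{equation}\label{eq:MA}
\omega_{\delta,\eps}=\theta+\delta\omega_0+dd^c\psi_{\delta,\eps}\qquad\text{satisfies}\qquad \omega_{\delta,\eps}^n=e^{\psi_{\delta,\eps}}(\sigma+\eps)^{1/r}\,\Omega.
\end{equation}
The form $\omega_{\delta,\eps}$ is a complete K\"ahler metric on $V$ of finite volume. Being bounded above, $\psi_{\delta,\eps}$ extends to a $(\theta+\delta\omega_0)$-plurisubharmonic function on $W$. Differentiating \eqref{eq:MA} gives
\begin{equation}\label{eq:ricci}
\Ric\omega_{\delta,\eps}=-\omega_{\delta,\eps}+\delta\omega_0+\eta-\Theta_\eps\ \ge\ -\omega_{\delta,\eps}-\beta_\eps.
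\end{equation}

\subsection{Bounds for the potentials}
We first show that the potentials have arbitrarily mild singularities, uniformly in the two parameters.

\begin{lemma}\label{lem:bounds}
There is a constant $C$, and for each $0<\tau\le1$ a constant $C_\tau$, all independent of $\delta$ and $\eps$, such that
\[ 2\tau g-C_\tau\le\psi_{\delta,\eps}\le C. \]
\end{lemma}

\begin{proof}
We omit the subscripts and let constants change from line to line. By \eqref{eq:MA} and \eqref{eq:stokes},
\[ \int_Ve^\psi\sigma^{1/r}\,\Omega\le(P+\delta\{\omega_0\})^n\le(P+\{\omega_0\})^n. \]
Jensen's inequality then bounds from above the mean of $\psi$ on a fixed ball that is relatively compact in $V\setminus\Supp N$. Since $\psi-\sup\psi$ is uniformly bounded in $L^1(W)$, the upper bound follows.

For the lower bound, consider $v=(1-\tau)f_\tau+\tau(g+\rho)$ on $W\setminus G$. By \eqref{eq:g} and the choice of $f_\tau$,
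\[ \theta+dd^cv\ge-\tau\omega_0+2\tau\omega_0+\tau\,dd^c\rho=\tau\widehat\omega. \]
The function $\psi-v$ differs from $(1-\tau)\rho-\tau g$ by a bounded function. By \eqref{eq:rho}, applied with $\tau/2$, it tends to $+\infty$ along $G$. It therefore attains its minimum at a point $x\in W\setminus G$, and at this point $\omega\ge\tau\widehat\omega$. Now $\widehat\omega^n$ is uniformly comparable to $e^\rho\Omega$, and $\sigma+\eps\le2$. So \eqref{eq:MA} yields $\psi(x)\ge\rho(x)-C_\tau$. Using $\rho\le0$ and \eqref{eq:rho}, we conclude that
\[ \psi-v\ge\psi(x)-v(x)\ge\rho(x)-\tau g(x)-C_\tau\ge-C_\tau. \]
Hence $\psi\ge\tau(g+\rho)-C_\tau\ge2\tau g-C_\tau$.
\end{proof}

\begin{lemma}\label{lem:monotone}
For fixed $\delta$, the functions $\psi_{\delta,\eps}$ increase as $\eps$ decreases.
\end{lemma}

\begin{proof}
Let $\eps>\eps'$, and put $\omega=\omega_{\delta,\eps'}$. The function $h=\psi_{\delta,\eps}-\psi_{\delta,\eps'}$ is bounded, and $(\omega+dd^ch)^n\ge e^h\omega^n$ by \eqref{eq:MA}. The inequality of arithmetic and geometric means gives $n+\Delta_\omega h\ge ne^{h/n}$. Since $\omega$ is complete with bounded curvature, the Omori--Yau maximum principle provides points $x_j$ with $h(x_j)\to\sup h$ and $\limsup\Delta_\omega h(x_j)\le0$. Thus $\sup h\le0$.
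\end{proof}

\subsection{The error in the Ricci bound}
The orthogonality of $P$ and $N$ is used in the next lemma, and only there.

\begin{lemma}\label{lem:error}
There are sequences $\delta_j\to0$ and $\eps_j\to0$ such that $\int_V\beta_{\eps_j}\wedge\omega_{\delta_j,\eps_j}^{n-1}\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:stokes}, we have
\[ \int_V\Theta_\eps\wedge\omega_{\delta,\eps}^{n-1}=\{N\}\cdot(P+\delta\{\omega_0\})^{n-1}. \]
The right side does not depend on $\eps$, and tends to $0$ with $\delta$. It therefore suffices to fix $\delta$ and prove that
\begin{equation}\label{eq:concentration}
\lim_{\eps\to0}\int_V\lambda_\eps\,\omega_0\wedge\omega_{\delta,\eps}^{n-1}=0.
\end{equation}

Put $\varphi_\eps=\frac12(\psi_{\delta,\eps}-f_\delta)$, and consider on $V$ the measures
\[ m_\eps=(\theta_\delta+dd^c\varphi_\eps)^n=2^{-n}(\theta_\delta+\omega_{\delta,\eps})^n. \]
They dominate $\omega_0\wedge\omega_{\delta,\eps}^{n-1}$ up to a factor depending only on $\delta$. By \eqref{eq:stokes}, each has mass $\int_W\theta_\delta^n$.

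By Lemmas \ref{lem:bounds} and \ref{lem:monotone}, the functions $\varphi_\eps$ increase almost everywhere, as $\eps\to0$, to a $\theta_\delta$-plurisubharmonic function $\varphi_0$. As $\varphi_0\ge\varphi_1$, this function is locally bounded on $V$. Let $m_0=(\theta_\delta+dd^c\varphi_0)^n$ on $V$. Theorem \ref{thm:BT} shows that $m_\eps\to m_0$ against compactly supported continuous functions, that $m_0(V\cap\Supp N)=0$, and that $m_0$ also has mass $\int_W\theta_\delta^n$. Since no mass is lost, the convergence holds against all bounded continuous functions on $V$.

For fixed $\eps'$ we have $\lambda_\eps\le\lambda_{\eps'}$ whenever $\eps\le\eps'$, and so
\[ \limsup_{\eps\to0}\int_V\lambda_\eps\,dm_\eps\le\int_V\lambda_{\eps'}\,dm_0. \]
As $\eps'\to0$, the right side tends to $m_0(V\cap\Supp N)=0$. This proves \eqref{eq:concentration}.
\end{proof}

\subsection{Proof of the theorem}
We now combine these estimates with the Schwarz lemma.

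\begin{proof}[Proof of Theorem \ref{main:current}]
Let $\omega_j$, $\psi_j$ and $\beta_j$ be the objects attached to the sequences in Lemma \ref{lem:error}. By Lemma \ref{lem:bounds}, after passing to a subsequence, $\psi_j$ converges in $L^1(W)$ to a $\theta$-plurisubharmonic function $\psi$, and $\psi\ge2\tau g-C_\tau$ for every $0<\tau\le1$. Thus each Lelong number of $\psi$ is at most $2\tau$ times that of $g$, for all such $\tau$. The closed positive current $T=\theta+dd^c\psi\in P$ therefore has no nonzero Lelong numbers. On $V$, it is the weak limit of the $\omega_j$.

Set $b_j=\tr_{\omega_j}\beta_j$. Since $\beta_j\ge0$, we have $\beta_j\le b_j\omega_j$, and \eqref{eq:ricci} gives $\Ric\omega_j\ge-(1+b_j)\omega_j$. Let $w_j$ be the function that Proposition \ref{prop:schwarz} attaches to $\omega_j$ and $\gamma$. Then
\[ \int_Vw_j^2\,\omega_j^n\le n\int_V\beta_j\wedge\omega_j^{n-1}\longrightarrow0. \]
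Lemma \ref{lem:bounds} with $\tau=\frac12$ shows that $\omega_j^n\ge e^{g-C}\sigma^{1/r}\Omega$. The right side is independent of $j$ and positive almost everywhere. After passing to a further subsequence, we may therefore assume that $w_j\to0$ almost everywhere on $V$.

By definition, $a\tr_{\omega_j}\gamma\le(1+w_j)^2$. Consequently,
\[ \omega_j\ge\frac{a}{(1+w_j)^2}\,\gamma\qquad\text{and}\qquad\omega_j^n\ge\frac{(na)^n}{(1+w_j)^{2n}}\,\gamma^n. \]
Dominated convergence on compact subsets of $V$ turns the first inequality into $T\ge a\gamma$. Since $\int_V\omega_j^n\to P^n$, Fatou's lemma turns the second into $P^n\ge(na)^n\int_V\gamma^n$.
\end{proof}

We will apply the theorem in the following form. The subvariety $Z$ is allowed to lie in $B$ or in $N$.

\begin{corollary}\label{cor:numerical}
In the situation of Theorem \ref{main:current}, let $\alpha$ be a smooth semipositive $(1,1)$-form on $W$ with $\alpha\le\gamma$ on $V$.
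\begin{enumerate}
\item For every irreducible subvariety $Z\subset W$ of dimension $k>0$, we have $P^k\cdot Z\ge a^k\int_Z\alpha^k$.
\item If $\alpha$ is closed, then $P-a\{\alpha\}$ is nef.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $T$ is positive and $B$ has measure zero, the inequality $T\ge a\alpha$ holds on all of $W$. By Theorem \ref{thm:currents}(2), for every $\eps>0$ there is a smooth form $\theta'\in P$ with $\theta'+\eps\omega_0\ge a\alpha$. This gives (2). It also gives $(P+\eps\{\omega_0\})^k\cdot Z\ge a^k\int_Z\alpha^k$, and (1) follows by letting $\eps\to0$.
\end{proof}

\section{The algebraic theory}\label{sec:algebraic}

In this section, we prove Theorems \ref{main:singular} and \ref{main:open}. For the first, the decomposition required by Theorem \ref{main:current} comes from a resolution of $X$. For the second, it comes from a canonical model.

\subsection{Singular varieties}
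A K\"ahler form on a complex space is given locally by $dd^c$ of the restriction of a smooth strictly plurisubharmonic function under an embedding into an open subset of $\C^M$. For semi-log canonical pairs, see \cite[Chapter 5]{KolBook}. We need only the following properties. The space $X$ is reduced and $K_X+D$ is $\Q$-Cartier. Let $\nu\colon\bar X\to X$ be the normalization, and let $\bar D$ be the sum of the conductor and the strict transform of $D$. Then $\bar D$ is reduced, $(\bar X,\bar D)$ is log canonical, $K_{\bar X}+\bar D\sim_\Q\nu^*(K_X+D)$, and $\nu$ identifies $\bar X_\reg\setminus\bar D$ with $X_\reg\setminus D$.

\begin{proof}[Proof of Theorem \ref{main:singular}]
Take a log resolution of a connected component of $(\bar X,\bar D)$ by a projective morphism, and let $\mu\colon W\to X$ be the resulting map. The manifold $W$ is K\"ahler. Let $B$ be the sum of the strict transform of $\bar D$ and all exceptional divisors. Then $V=W\setminus B$ is an open subset of $X_\reg\setminus D$, so it carries the metric $\gamma$. Log canonicity means that
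\[ K_W+B\sim_\Q\mu^*(K_X+D)+N \]
with $N$ effective and exceptional.

Put $L=\{\mu^*(K_X+D)\}$ and $h=\{\mu^*\omega_X\}$. The class $h$ is nef with $h^n>0$. A Cartier multiple of $K_X+D$ has a smooth metric, whose curvature is bounded below by a multiple of $-\omega_X$. Hence $L+th$ is nef for large $t$. Let $t_0\in\R$ be the smallest number such that $L+t_0h$ is nef.

Let $t>\max\{t_0,0\}$. The class $P=L+th$ is nef, and $P^n\ge(t-t_0)^nh^n>0$. It is represented by the pullback of a smooth form on $X$, while each component of $N$ has image of dimension at most $n-2$. Therefore $P^{n-1}\cdot\{N\}=0$. We may thus apply Corollary \ref{cor:numerical}(2) with $\eta=t\mu^*\omega_X$ and $\alpha=c\,\mu^*\omega_X$, and we find that $L+(t-ac)h$ is nef. It follows that $t_0\le\max\{t_0,0\}-ac$, which forces $t_0\le-ac$. That is,
\begin{equation}\label{eq:nef}
L-ac\,h\quad\text{is nef.}
\end{equation}

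In particular, $L$ is nef with $L^n>0$. By Theorem \ref{thm:currents}(1) it contains a K\"ahler current, so $\mu^*(K_X+D)$ is big. The K\"ahler manifold $W$ is then Moishezon, hence projective. As this holds for each component, $X$ is a Moishezon space, and thus comes from a proper algebraic space \cite{Artin}.

Finally, let $Z\subset X$ be irreducible of dimension $k>0$. For a suitable component, there is an irreducible subvariety $Z'\subset W$ that is generically finite over $Z$. By \eqref{eq:nef}, we have $L^k\cdot Z'\ge(ac)^kh^k\cdot Z'>0$. Hence $(K_X+D)^k\cdot Z>0$, and the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90} shows that $K_X+D$ is ample.
\end{proof}

\subsection{Quasi-projective manifolds}
Let $Y$, $D$ and $U$ be as in Theorem \ref{main:open}, and let $\gamma$ be a K\"ahler metric on $U$ with holomorphic sectional curvature at most $-\kappa<0$. Fix an ample divisor $A$ on $Y$, and put $L_t=K_Y+D+tA$. The main step is to show that passing to the canonical model of $L_t$ does not modify $U$.

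\begin{proposition}\label{prop:model}
Let $t>0$ be a rational number such that $L_t$ is big. Then the map $\phi\colon Y\dashrightarrow Y_t$ to the canonical model of $L_t$ restricts to an open embedding of $U$. For every irreducible subvariety $Z\subset Y$ of dimension $k>0$ that meets $U$, we have
\begin{equation}\label{eq:volumes}
\vol_{Y|Z}(L_t)\ge\Bigl(\frac{a}{2\pi}\Bigr)^k\int_{Z\cap U}\gamma^k,\qquad\text{and moreover}\qquad \vol(L_t)\ge\Bigl(\frac{na}{2\pi}\Bigr)^n\int_U\gamma^n.
\end{equation}
\end{proposition}

\begin{proof}
For small rational $s>0$, the divisor $tA+sD$ is ample. Adding a general $\Q$-divisor in its class to $(1-s)D$, we can write $L_t\sim_\Q K_Y+\Delta$ with $(Y,\Delta)$ klt. So the canonical model exists by Theorem \ref{thm:BCHM}. Put $H=\phi_*L_t$. Choose a log resolution $p\colon W\to Y$ of $(Y,D)$ such that $q=\phi\circ p$ is a morphism, and write $p^*L_t=q^*H+N_0$ with $N_0$ effective and $q$-exceptional.

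Let $B$ be the sum of the strict transform of $D$ and all $p$-exceptional divisors. Then $W\setminus B$ is an open subset of $U$, and $K_W+B=p^*(K_Y+D)+N_1$ with $N_1$ effective and $p$-exceptional. Since $\phi^{-1}$ contracts no divisor, $N_1$ is also $q$-exceptional. The hypotheses of Theorem \ref{main:current} therefore hold with $P=\{q^*H\}$, with $N=N_0+N_1$, and with $\eta$ the pullback of a K\"ahler form in $\{tA\}$. As $P^n=(2\pi)^n\vol(L_t)$, we get the second inequality in \eqref{eq:volumes}.

Set $W'=p^{-1}(U)$. Apply Corollary \ref{cor:numerical}(1) to $\alpha=p^*(\chi\gamma)$, where $0\le\chi\le1$ is smooth with compact support in $U$, and let $\chi$ increase to $1$. For every irreducible $Z'\subset W$ of dimension $k>0$, we obtain
\begin{equation}\label{eq:upstairs}
(2\pi)^k(q^*H)^k\cdot Z'\ge a^k\int_{Z'\cap W'}(p^*\gamma)^k.
\end{equation}
In particular, an irreducible curve that meets $W'$ and is contracted by $q$ is also contracted by $p$.

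The fibers of $q$ are connected and projective, so any two points of a fiber are joined by a chain of curves in that fiber. Moving along such a chain, we see that $p$ maps each fiber of $q$ that meets $W'$ to a single point of $U$. Hence $W'=q^{-1}(Y')$ for the open set $Y'=Y_t\setminus q(W\setminus W')$. Since $q_*\mathcal O_W=\mathcal O_{Y_t}$, the map $p|_{W'}$ factors through a morphism $\pi\colon Y'\to U$, which is proper and birational. It agrees with $\phi^{-1}$, so it contracts no divisor. But $U$ is smooth, so the exceptional locus of $\pi$ is empty or of pure codimension one. Thus $\pi$ is an isomorphism, which proves the first assertion.

Now let $Z_t\subset Y_t$ be the closure of $\phi(Z\cap U)$. For divisible $m$ we have $H^0(Y,mL_t)=H^0(Y_t,mH)$, compatibly with restriction to $U$. A section therefore vanishes on $Z$ if and only if it vanishes on $Z_t$. Since $H$ is ample, this gives $\vol_{Y|Z}(L_t)=H^k\cdot Z_t$. Choose an irreducible $Z'\subset W$ that is generically finite over $Z$. It has the same degree over $Z_t$, and dividing \eqref{eq:upstairs} by this degree yields the first inequality in \eqref{eq:volumes}.
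\end{proof}

These bounds do not depend on $t$, which allows us to remove the auxiliary divisor $A$.

\begin{theorem}\label{thm:volumes}
The divisor $K_Y+D$ is big, $\Bp(K_Y+D)\subset D$, and the inequalities \eqref{eq:volumes} hold for $t=0$.
\end{theorem}

\begin{proof}
Let $t_0$ be the infimum of the real numbers $t>0$ for which $L_t$ is big. By \eqref{eq:volumes} and the continuity of the volume, $L_{t_0}$ is big. Bigness is an open condition, so $t_0=0$. Thus $L_0=K_Y+D$ is big, which recovers the theorem of \cite{Gue22}, and Proposition \ref{prop:model} applies to all rational $t>0$.

Suppose that an irreducible component $Z$ of $\Bp(L_0)$ meets $U$. By Theorem \ref{thm:ELMNP}(1) and (2), $Z$ has positive dimension and $\vol_{Y|Z}(L_t)\to0$ as $t\to0$. This contradicts \eqref{eq:volumes}, because $\int_{Z\cap U}\gamma^{\dim Z}>0$. Hence $\Bp(L_0)\subset D$. The inequalities for $t=0$ now follow from Theorem \ref{thm:ELMNP}(3).
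\end{proof}

\begin{proof}[Proof of Theorem \ref{main:open}]
The first assertion is part of Theorem \ref{thm:volumes}. If $A$ is very ample, it implies that $|m(K_Y+D)-A|$ has no base points in $U$ for sufficiently divisible $m$. Hence $|m(K_Y+D)|$ embeds $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:isolated}]
Choose a projective resolution $\mu\colon Y\to X$ that is an isomorphism over $U=X_\reg$, such that $D=Y\setminus U$ is a simple normal crossing divisor. Let $H$ be ample on $X$. By Theorem \ref{main:open}, the linear system $|m(K_Y+D)-\mu^*H|$ has no base points in $U$ for sufficiently divisible $m$. Its sections restrict to sections of $mK_X-H$ on $U$, and these extend to $X$ by normality. So $mK_X-H$ has finite base locus and is nef. Therefore $K_X$ is ample.
\end{proof}

\subsection{Examples}
The first example shows that the conclusion of Theorem \ref{main:open} cannot be improved.

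\begin{example}\label{ex:ball}
Let $U$ be a non-compact quotient of the unit ball of dimension $n\ge2$ by a neat arithmetic lattice, with its Bergman metric. The boundary $D$ of its toroidal compactification $Y$ is a disjoint union of abelian varieties. By adjunction, $K_Y+D$ is trivial on $D$, so $\Bp(K_Y+D)=D$. In particular, Theorem \ref{main:singular} fails without the hypothesis $\gamma\ge c\,\omega_X$.

A metric of constant holomorphic sectional curvature $-\kappa$ satisfies $\Ric\gamma=-na\gamma$. Hence the bound for $\vol(K_Y+D)$ in Theorem \ref{thm:volumes} is an equality for compact ball quotients.
\end{example}

The second shows that, unlike in the compact case, ampleness is not a formal consequence of bigness and the absence of entire curves.

\begin{example}\label{ex:points}
Let $S$ be the blow-up at one point of a product of two curves of genus at least $2$, with exceptional curve $E$. Let $U$ be the complement in $S$ of three points of $E$. Every holomorphic map $\C\to U$ is constant, and every subvariety of $U$ is of log general type. However, pluricanonical forms on $U$ extend to $S$, and so vanish along $E\cap U$. Thus the conclusion of Theorem \ref{main:open} fails for $U$.
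\end{example}

Finally, the curvature has to stay away from zero.

\begin{example}
The metric $e^{|z|^2}\,i\,dz\wedge d\bar z$ on $\C$ has curvature $-e^{-|z|^2}<0$, and it dominates a K\"ahler form on $\PP^1$. Nevertheless, $K_{\PP^1}+\infty$ has negative degree.
\end{example}

\begin{remark}
We do not prove Theorem \ref{main:open} for a compact K\"ahler manifold $Y$ that is not known to be projective, because Theorems \ref{thm:BCHM} and \ref{thm:ELMNP} are algebraic. Theorem \ref{main:singular} covers that case when $\gamma$ dominates a K\"ahler form on $Y$.
\end{remark}

\appendix
\section{Review of some standard results}\label{sec:review}

This appendix records, in the form in which we use them, the results quoted above. In \S\S\ref{sec:poincare}--\ref{sec:currents}, $W$ is a compact K\"ahler manifold of dimension $n$, $B$ is a reduced simple normal crossing divisor with components defined by sections $s_i$, and $V=W\setminus B$.

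\subsection{Metrics of Poincar\'e type}\label{sec:poincare}
Let $\omega'$ be a K\"ahler form on $W$, and let $\Omega$ be a volume form on $V$ such that $\prod|s_i|^2\,\Omega$ extends to a smooth positive volume form on $W$. Put $\rho=-\sum\log\bigl((\log|s_i|^2)^2\bigr)$. If the norms $|s_i|$ are scaled to be small enough, then $\omega'+dd^c\rho$ is a complete K\"ahler metric on $V$ of finite volume. It dominates a multiple of $\omega'$, and its volume form is uniformly comparable to $e^\rho\Omega$. Other choices change $\rho$ by a bounded function and give uniformly equivalent metrics. Metrics in this equivalence class are said to be of \emph{Poincar\'e type}.

The following is the existence theorem of Cheng and Yau \cite{CY} for manifolds of bounded geometry, as applied to $V$ by Kobayashi \cite{Kob} and Tian--Yau \cite{TiY}.

\begin{theorem}\label{thm:poincare}
There is a function $\psi\in C^\infty(V)$ such that $\omega=\omega'+dd^c\psi$ is a K\"ahler metric of Poincar\'e type with bounded curvature, $\psi-\rho$ and $|d\psi|_\omega$ are bounded, and $\omega^n=e^\psi\,\Omega$.
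\end{theorem}

For this metric and any smooth closed $(k,k)$-form $\zeta$ on $W$, we have
\begin{equation}\label{eq:stokes}
\int_V\zeta\wedge\omega^{n-k}=\int_W\zeta\wedge(\omega')^{n-k}.
\end{equation}
Indeed, the difference of the integrands is bounded with respect to $\omega$, and it is the differential of a bounded form. As $\omega$ is complete and has finite volume, Gaffney's form of Stokes' theorem \cite{Gaffney} applies.

\subsection{Monge--Amp\`ere measures}
Let $\omega'$ be a K\"ahler form on $W$. The $\omega'$-plurisubharmonic functions with supremum $0$ form a compact subset of $L^1(W)$. For an $\omega'$-plurisubharmonic function $\varphi$ on $W$ that is locally bounded on $V$, let $m(\varphi)$ be the measure $(\omega'+dd^c\varphi)^n$ on $V$. The first two statements below are due to Bedford and Taylor \cite{BT}. The third is due to Guedj and Zeriahi \cite[\S1]{GZ}.

\begin{theorem}\label{thm:BT}
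For functions of this kind, the following hold.
\begin{enumerate}
\item The measure $m(\varphi)$ puts no mass on proper analytic subsets of $V$.
\item If $\varphi_j$ increases almost everywhere to $\varphi$, then $m(\varphi_j)\to m(\varphi)$ against compactly supported continuous functions on $V$.
\item If $\varphi\le\varphi'$ and $m(\varphi)$ has total mass $\int_W(\omega')^n$, then so does $m(\varphi')$.
\end{enumerate}
\end{theorem}

\subsection{Positive currents}\label{sec:currents}
The first part of the next theorem is due to Demailly and P\u{a}un \cite{DP}. The second is a special case of Demailly's regularization theorem \cite[Theorem 1.1]{Dem}.

\begin{theorem}\label{thm:currents}
Let $P\in H^{1,1}(W,\R)$, and let $\omega'$ be a K\"ahler form.
\begin{enumerate}
\item If $P$ is nef and $P^n>0$, then $P$ contains a current that dominates a K\"ahler form. Its potential can be chosen to be smooth outside a proper analytic subset and to tend to $-\infty$ along that subset.
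\item Let $T\in P$ be a closed positive current with no nonzero Lelong numbers, and let $\alpha$ be a continuous real $(1,1)$-form with $T\ge\alpha$. Then for every $\eps>0$, the class $P$ contains a smooth form $\theta'\ge\alpha-\eps\omega'$.
\end{enumerate}
\end{theorem}

\subsection{Canonical models and restricted volumes}
Let $Y$ be a smooth projective variety. We use the following result of Birkar, Cascini, Hacon and McKernan \cite[Theorem 1.2]{BCHM}.

\begin{theorem}\label{thm:BCHM}
Let $L$ be a big $\Q$-divisor with $L\sim_\Q K_Y+\Delta$ for a klt pair $(Y,\Delta)$. There is a birational map $\phi\colon Y\dashrightarrow Y^c$ to a normal projective variety, the canonical model, such that $\phi^{-1}$ contracts no divisor and $H=\phi_*L$ is $\Q$-Cartier and ample. On any common resolution $p\colon W\to Y$, $q\colon W\to Y^c$, the divisor $p^*L-q^*H$ is effective and $q$-exceptional.
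\end{theorem}

Let $A$ be ample. The \emph{augmented base locus} $\Bp(L)$ of a $\Q$-divisor $L$ is the stable base locus of $L-\eps A$ for small rational $\eps>0$. For an irreducible subvariety $Z$ of dimension $k>0$, the \emph{restricted volume} is
\[ \vol_{Y|Z}(L)=\limsup_m\frac{k!}{m^k}\dim\operatorname{im}\bigl(H^0(Y,mL)\to H^0(Z,mL|_Z)\bigr), \]
where $m$ runs over sufficiently divisible integers, and $\vol(L)=\vol_{Y|Y}(L)$. The following facts are proved in \cite[Proposition 1.1 and \S5]{ELMNP}.

\begin{theorem}\label{thm:ELMNP}
Let $L$ be a big $\Q$-divisor, and let $t$ tend to $0$ through positive rational numbers.
\begin{enumerate}
\item The set $\Bp(L)$ has no isolated points.
\item If $Z$ is an irreducible component of $\Bp(L)$, then $\vol_{Y|Z}(L+tA)\to0$.
\item If $Z\not\subset\Bp(L)$, then $\vol_{Y|Z}(L+tA)\to\vol_{Y|Z}(L)$.
\end{enumerate}
\end{theorem}

\end{document}
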